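\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Pan}{\mathbf P^{1,\mathrm{an}}_k}
\newcommand{\sO}{\mathscr O}
\newcommand{\sM}{\mathscr M}
\newcommand{\sB}{\mathscr B}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\divi}{\mathrm{div}}

\title[On Pfister's conjecture for surfaces]{On Pfister's conjecture for surfaces\\ over real closed fields}
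\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a field of transcendence degree~$2$ over an arbitrary real closed field has $u$-invariant at most~$4$, as conjectured by Pfister. This is deduced from Benoist's theorem over the real numbers by means of a new local-global principle for quadratic forms over function fields of surfaces over complete non-archimedean fields. The same principle yields the Hasse principle for forms in at least~$11$ variables over function fields of $p$-adic surfaces.
\end{abstract}

\maketitle

\section*{Introduction}

A quadratic form over a field~$F$ is \emph{torsion} if its class in the Witt group of~$F$ has finite order. By a theorem of Pfister, this means that it has signature zero at every ordering of~$F$. The $u$-invariant $u(F)$, as defined by Elman and Lam~\cite{EL}, is the supremum of the dimensions of the anisotropic torsion forms over~$F$.

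Pfister conjectured in \cite[Conjecture~2]{Pfi82} that $u(F)\leq 2^d$ whenever~$F$ has transcendence degree~$d$ over a real closed field~$R$ (see also \cite[XIII, Question~6.5]{Lam}). The case $d\leq 1$ is classical. For $d=2$, the classical bound is $u(F)\leq 6$ (see \cite[Chapter~8]{Pfi95}). Benoist \cite[Theorem~0.12]{Ben} lowered it to~$4$ when $R=\R$. As he points out in \cite[\S0.5]{Ben}, his proof rests on Hodge theory and does not apply when~$R$ is non-archimedean. Moreover, a closely related theorem of his is false over such fields \cite[Proposition~0.7]{Ben}. Our first result settles the case $d=2$ of the conjecture.

\begin{ithm}[see Theorem~\ref{thm:u}]
\label{th:A}
Let~$F$ be a field of transcendence degree~$2$ over a real closed field~$R$. Then $u(F)\leq 4$, with equality if~$F$ is finitely generated over~$R$.
\end{ithm}

To our knowledge, this is new already for $F=R(x,y)$, where~$R$ is the field of real Puiseux series. The substance of the theorem lies in the case where~$F$ can be ordered. Indeed, Beraldo~\cite{Bera} has recently proved Lang's conjecture on non-real function fields over~$\R$, and mentions that his argument should transfer to all real closed fields. That argument starts from an expression of~$-1$ as a sum of squares.

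Theorem~\ref{th:A} implies that period and index coincide for the classes of $\Br(F)$ that vanish over all real closures of~$F$ (Corollary~\ref{cor:perind}). Over~$\R$, it supplies uniform degree bounds in Benoist's theorem (Corollary~\ref{cor:bounded}).

We pass from~$\R$ to non-archimedean fields by means of a local-global principle. If~$k$ is a complete non-archimedean field and~$F$ is an extension of~$k$, let $V(F/k)$ be the set of non-trivial non-archimedean absolute values on~$F$ whose restriction to~$k$ is either the given one or the trivial one.

\begin{ithm}[see Theorem~\ref{thm:lgp}]
\label{th:B}
Let~$k$ be a complete non-archimedean field of characteristic~$0$ such that $\sqrt{|k^*|}\neq\R_{>0}$. Let~$S$ be a smooth, projective, geometrically connected surface over~$k$. A quadratic form~$q$ of dimension~$\geq 5$ over $F=k(S)$ is isotropic as soon as the following two conditions hold:
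\begin{enumerate}[(a)]
\item $q$ is isotropic over the completion~$F_v$ for every $v\in V(F/k)$;
\item $q$ has Witt index~$\geq 2$ over the completion of~$F$ along all but finitely many irreducible curves of~$S$.
\end{enumerate}
\end{ithm}

The hypothesis on $|k^*|$ holds whenever this group is countable. Neither~(b) nor the bound on the dimension can be removed (Proposition~\ref{prop:cex}). Condition~(b) is however often automatic, which leads to the next theorem.

\begin{ithm}[see Corollaries~\ref{cor:padic} and~\ref{cor:doubling}]
\label{th:C}
Let~$F$ be the function field of a surface over a complete discretely valued field~$k$ of characteristic~$0$, with residue field~$\kappa$.
\begin{enumerate}[(i)]
\item If~$k$ is a $p$-adic field, a quadratic form of dimension~$\geq 11$ over~$F$ is isotropic if it is isotropic over~$F_v$ for all $v\in V(F/k)$.
\item Suppose that $\mathrm{char}(\kappa)\neq 2$, and let $n\geq 1$. If $u(\ell)\leq 2^jn$ for every finitely generated extension $\ell/\kappa$ of transcendence degree $j\leq 2$, then $u(F)\leq 8n$.
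\end{enumerate}
\end{ithm}

For function fields of curves, results of this kind are due to Harbater, Hartmann and Krashen~\cite{HHK}, to Colliot-Th\'el\`ene, Parimala and Suresh~\cite{CTPS} and to Mehmeti~\cite{Meh}. In higher dimension, Leep~\cite{Leep} bounds $u$-invariants by way of systems of quadratic forms, whereas the hypothesis of~(ii) concerns single forms only.

Here is the plan of the proof of Theorem~\ref{th:B}. A pencil presents~$F$ as the function field of a curve~$C$ over $K=k(t)$. Mehmeti's theorem on curves provides zeros of~$q$ locally on the Berkovich line with coordinate~$t$, and we need to glue them. We view them as points of a $K$-variety~$Z$ that parametrises sections of a quadric bundle over~$C$. Field patching usually relies on a transitive action of a rational group, and no such action on~$Z$ is available. As a substitute, we prove in~\S\ref{sec:quadrics} that any two local zeros give rise to rational parametrisations of~$Z$ that are submersive above a common point. We show in~\S\ref{sec:complete} that this suffices for patching. Theorem~\ref{th:A} is deduced in~\S\ref{sec:real}. The arguments of~\S\ref{sec:quadrics} are specific to curves, and we obtain nothing on Pfister's conjecture for $d\geq 3$.

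\bigskip
\emph{Notation.}
Quadratic forms over fields are non-degenerate, except for the fibres of quadratic bundles. Complete non-archimedean fields are non-trivially valued, and $\sqrt{|k^*|}$ is the divisible hull of $|k^*|$ in $\R_{>0}$. Over such a field~$\Omega$, we use two consequences of the implicit function theorem: smooth morphisms are open on $\Omega$-points, and the $\Omega$-points of a dense Zariski open subset of a smooth variety~$X$ are dense in $X(\Omega)$. Tensor products of bundles are denoted by juxtaposition, and extensions of scalars are often left implicit.

\section{Quadric bundles over curves}
\label{sec:quadrics}

\subsection{Admissible zeros}
\label{subsec:admissible}

Throughout~\S\ref{sec:quadrics}, we fix a field~$K$ of characteristic~$0$, a smooth, projective, geometrically connected curve~$C$ over~$K$, of genus~$g$ and with canonical bundle~$\omega$, and a quadratic form~$q$ of dimension $N\geq 5$ over $K(C)$. We make the following assumption.
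\begin{enumerate}
\item[(H)] The form~$q$ is isotropic over the completion of $K(C)$ at every closed point of~$C$, and has Witt index~$\geq 2$ over all but finitely many of these completions.
\end{enumerate}

\begin{lem}
\label{lem:model}
The form~$q$ is the generic fibre of a quadratic map $q:E\to M$, from a vector bundle to a line bundle on~$C$, whose fibre~$q_c$ at any closed point~$c$ has rank~$\geq 3$ and has a zero outside of its radical.
\end{lem}

\begin{proof}
A diagonalisation of~$q$ provides unimodular lattices at almost all points, and their reductions are isotropic by~(H). Let~$\pi$ be a uniformiser at one of the remaining points. Over the completion, write $q\simeq H\perp q'\perp\pi q''$, where~$H$ is the hyperbolic plane and $q'$, $q''$ are unimodular. Then $\pi^{-1}q\simeq H\perp q''\perp\pi q'$. As one of $q'$, $q''$ has positive dimension, either~$q$ or $\pi^{-1}q$ is integral on a lattice whose reduction has the required properties. These local choices define~$E$ and~$M$.
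\end{proof}

We fix such a model and set $b(x,x')=q(x+x')-q(x)-q(x')$. We also fix a non-empty finite set~$\Sigma$ of closed points of~$C$ outside of which~$q_c$ is non-degenerate of Witt index~$\geq 2$.

\begin{defn}
Let $K'/K$ be a field extension and~$L$ be a line bundle on~$C_{K'}$. A \emph{regular zero} of~$q$ over~$K'$, with values in~$L$, is a section $f\in H^0(C_{K'},EL)$ such that $q(f)=0$ and such that $b(f,-):E\to LM$ is surjective. We denote the kernel of this surjection by~$f^\perp$. A regular zero is \emph{admissible} if~$L$ is the pull-back of a line bundle on~$C$.
\end{defn}

The rest of~\S\ref{sec:quadrics} establishes the following statement.

\begin{thm}
\label{thm:param}
\begin{enumerate}[(i)]
\item If $K'/K$ is algebraic and if~$q$ is isotropic over $K'(C)$, then~$q$ has an admissible zero over~$K'$.
\item Let~$\Omega$ be a complete non-archimedean field containing~$K$ as a dense subfield. Let $K_1$, $K_2$ be intermediate fields over which~$q$ has admissible zeros. Then there exist a smooth $K$-variety~$Z$ whose points are admissible zeros of~$q$, smooth morphisms $\pi_i:P_i\to Z_{K_i}$ from $K_i$-rational varieties~$P_i$, and points $p_i\in P_i(\Omega)$ such that $\pi_1(p_1)=\pi_2(p_2)$.
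\end{enumerate}
\end{thm}

\subsection{Two lemmas on vector bundles}

In this paragraph, we work on the curve deduced from~$C$ by extending the scalars to an algebraically closed field.

\begin{lem}
\label{lem:span}
Let~$G$ be a vector bundle and~$A$ be a line bundle. There is an integer $d(G,A)\geq 1$ with the following property. Given a set~$D$ of at least $d(G,A)$ points and, for each $c\in D$, a spanning subset~$S_c$ of the fibre $G(c)$, one can choose vectors $e_c\in S_c$ so that no non-zero morphism $G\to A$ kills all of them.
\end{lem}

\begin{proof}
The line subbundles of $G^\vee A$ have degree bounded above. Hence there is an integer $n\geq 1$ such that a non-zero morphism $G\to A$ vanishes on at most~$n$ fibres. Set $d(G,A)=n+\dim\Hom(G,A)$, and choose the vectors one at a time. As long as a non-zero morphism~$s$ kills those already chosen, pick an unused point~$c$ with $s(c)\neq 0$ and a vector $e_c\in S_c$ not killed by~$s$. Each choice lowers the dimension of the space of such morphisms, so that this space vanishes after at most $\dim\Hom(G,A)$ steps. The remaining vectors are chosen arbitrarily.
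\end{proof}

The point of the next lemma is that the bound does not depend on~$L$.

\begin{lem}
\label{lem:vanishing}
Let~$G$ be a vector bundle of rank~$\geq 3$ and~$m$ be an integer. There is an integer~$a$ with the following property. Let~$A$ be a line bundle of degree~$\geq a$, and $\varphi:G\to L$ be a surjection onto a line bundle such that $\varphi\circ s\neq 0$ for every non-zero $s:A^{-1}\to G$. Then $H^1(\Ker(\varphi)L')=0$ for every line bundle~$L'$ of degree $\geq\deg L-m$.
\end{lem}

\begin{proof}
Otherwise, Serre duality yields a non-zero morphism $\Ker(\varphi)\to\omega L'^{-1}$. Its kernel~$G'$ has rank $\mathrm{rk}(G)-2\geq 1$, and
\[
\deg G'\geq(\deg G-\deg L)-(2g-2-\deg L')\geq\deg G-m-2g+2.
\]
If~$a$ is large enough, the Riemann--Roch theorem provides a non-zero morphism $A^{-1}\to G'$. This contradicts the hypothesis on~$\varphi$.
\end{proof}

\subsection{Projecting from a regular zero}
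\label{subsec:projecting}

Let~$A$ and~$L$ be line bundles on~$C$. We call a section of~$EL$ \emph{$A$-general} if no non-zero morphism $E\to A$ kills it. Regularity and $A$-generality are open conditions. The $A$-general regular zeros with values in~$L$ therefore form an open subscheme~$Z$ of the scheme defined by the equation $q(f)=0$ in the affine space $H^0(C,EL)$. Note that~$Z$ is defined over~$K$.

We now fix an extension $K'/K$ and a regular zero~$f_0$ over~$K'$, with values in a line bundle~$L_0$, and we use~$f_0$ to describe~$Z_{K'}$. The description involves elementary transformations of vector bundles. These appear in the study of sections of quadric surface bundles in~\cite{HT}, and the idea of killing~$H^1$ by general elementary transformations is familiar from~\cite{GHS}.

View~$f_0$ as a subbundle $L_0^{-1}\subset E$. Set $\bar E=E/L_0^{-1}$ and $E_0=f_0^\perp/L_0^{-1}$, so that there is an exact sequence
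\begin{equation}
\label{eq:Ebar}
0\to E_0\to\bar E\xrightarrow{\,b(f_0,-)\,}L_0M\to 0.
\end{equation}
The bundle~$E_0$ has rank $N-2\geq 3$ and inherits a quadratic map $q_0:E_0\to M$. Each fibre of~$q$ is the orthogonal sum of a hyperbolic plane and of the corresponding fibre of~$q_0$. Thus~$q_0$ is non-zero on every fibre, is non-degenerate away from~$\Sigma$, and is isotropic at every point of~$C_{K'}$ that lies above a \emph{closed} point of $C\setminus\Sigma$.

Let~$Y$ be the open subvariety of the affine space $H^0(C_{K'},LL_0M)$ consisting of the non-zero sections~$y$ whose divisor~$\Delta_y$ is reduced and disjoint from~$\Sigma$. It is non-empty if $\deg L$ is large. Let $Q\to Y$ parametrise the pairs $(y,e)$, where~$e$ is an isotropic line subbundle of $E_0|_{\Delta_y}$. This morphism is smooth, with geometrically irreducible fibres: its fibre above~$y$ is the Weil restriction, from~$\Delta_y$, of a smooth quadric of positive dimension. Such a fibre is rational as soon as it has a rational point.

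We call $(y,e)$ \emph{$A$-general} if no non-zero morphism $E_0\to A$ kills~$e$. Such pairs form an open subset $Q^0\subset Q$. We denote by $E_0^e\subset E_0$ the subsheaf of those sections whose restriction to~$\Delta_y$ lies in~$e$.

\begin{lem}
\label{lem:hecke}
Let~$m$ be an integer. If $\deg A$ is large enough in terms of~$m$ and~$f_0$, then $H^1(E_0^eL')=0$ for every geometric point $(y,e)$ of~$Q^0$ and every line bundle~$L'$ of degree $\geq\deg L-m$.
\end{lem}

\begin{proof}
Otherwise, there is a non-zero morphism $E_0^e\to\omega L'^{-1}$. As $E_0(-\Delta_y)\subset E_0^e$, it extends to a morphism $E_0\to\omega L'^{-1}(\Delta_y)$, which kills~$e$. The target has degree at most $2g-2+m+\deg(L_0M)$, hence embeds into~$A$. This is a contradiction.
\end{proof}

Let $Z(f_0)\subset Z_{K'}$ be the open subset of those~$f$ that are nowhere proportional to~$f_0$ and for which $y=b(f,f_0)$ belongs to~$Y$. The image~$\bar f$ of such an~$f$ in $H^0(\bar EL)$ spans, along~$\Delta_y$, an isotropic line subbundle~$e$ of $E_0|_{\Delta_y}$. This defines a morphism $Z(f_0)\to Q$.

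\begin{prop}
\label{prop:structure}
Suppose that $\deg A$ is large enough in terms of~$f_0$, and that $\deg L$ is large enough in terms of~$f_0$ and~$A$.
\begin{enumerate}[(i)]
\item The scheme~$Z$ is smooth, and $Z(f_0)$ is dense in~$Z_{K'}$.
\item As a scheme over~$Q$, the scheme $Z(f_0)$ is an open subset of a torsor under a vector bundle on~$Q^0$.
\item The morphism $Z(f_0)\to Y$ is surjective. If $y\in Y(K')$ and if the points of~$\Delta_y$ lie above closed points of~$C$, its fibre above~$y$ has a $K'$-point.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We may assume~$K'$ algebraically closed. Let $f\in Z(K')$. As~$b$ is generically non-degenerate, a non-zero $s:A^{-1}M\to E$ induces a non-zero morphism $b(s,-):E\to A$, so that $b(f,s)\neq 0$. Lemma~\ref{lem:vanishing} therefore applies to $b(f,-):E\to LM$. It gives
\[
H^1(f^\perp L)=H^1(f^\perp L(-c))=0\quad\text{for all }c\in C(K').
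\]
By the first vanishing, the differential $H^0(EL)\to H^0(L^2M)$ of~$q$ at~$f$ is onto. Hence~$Z$ is smooth at~$f$, with tangent space $H^0(f^\perp L)$. By the second, evaluation at~$c$ is a smooth morphism from~$Z$ to the smooth locus of the affine cone $\{q_c=0\}$. This cone has dimension $N-1$. It is irreducible and lies in no hyperplane, since~$q_c$ has rank~$\geq 3$.

It follows that the~$f$ for which $b(f,f_0)$ vanishes at a point of~$\Sigma$ form a nowhere dense closed subset of~$Z$. So do those that are proportional to~$f_0$ at some point of~$C$, since this condition has codimension $N-2\geq 2$ at each point. Let~$Z'$ be the complement of these two subsets.

For $f\in Z'$, the linear forms $b(f,-)$ and $b(f_0,-)$ are independent on every fibre of~$E$. Away from~$\Sigma$, this holds because~$b$ is non-degenerate. On~$\Sigma$, it holds because both are non-zero and only the second one kills~$f_0$. Lemma~\ref{lem:vanishing} thus applies to the surjection $b(f,-):f_0^\perp\to LM$, and gives $H^1((f^\perp\cap f_0^\perp)L)=0$. Consequently, the map $b(f_0,-):H^0(f^\perp L)\to H^0(LL_0M)$ is onto. The morphism $f\mapsto b(f,f_0)$ is therefore smooth on~$Z'$, and the inverse image $Z(f_0)$ of~$Y$ is dense.

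(ii) We first check that the image $(y,e)$ of any $f\in Z(f_0)$ lies in~$Q^0$. Let $s:E_0\to A$ kill~$e$. As $\mathrm{Ext}^1(L_0M,A)=0$, it extends to a morphism $\tilde s:\bar E\to A$. The section $\tilde s(\bar f)$ of~$AL$ vanishes on~$\Delta_y$, hence equals~$ay$ for some $a:L_0M\to A$. Then $\tilde s-a\circ b(f_0,-)$ kills~$\bar f$. As~$f$ is $A$-general, this morphism is zero, and so is its restriction~$s$ to~$E_0$.

Let $\sB\to Q^0$ parametrise the sections $\bar f\in H^0(\bar EL)$ that lift~$y$ in~\eqref{eq:Ebar} and whose restriction to~$\Delta_y$ lies in~$eL$. As $H^1(E_0L)=0$, the lifts of~$y$ form an affine space under $H^0(E_0L)$. The second condition is the vanishing of an affine map whose linear part
\[
H^0(E_0L)\to H^0\big(\Delta_y,(E_0|_{\Delta_y}/e)L\big)
\]
is onto, by Lemma~\ref{lem:hecke}. Thus~$\sB$ is a torsor under a vector bundle on~$Q^0$ with fibres $H^0(E_0^eL)$.

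Every point~$\bar f$ of~$\sB$ lifts uniquely to a section~$f$ of~$EL$ with $q(f)=0$. Indeed, if~$\tilde f$ is a local lift of~$\bar f$, then~$y$ divides $q(\tilde f)$, and the only isotropic lift is
\[
f=\tilde f-\frac{q(\tilde f)}{y}\,f_0.
\]
This construction works in families. On the open subset of~$\sB$ where~$\bar f$ vanishes at no point of~$\Delta_y$, the line~$e$ is determined by~$f$. There, the zero~$f$ is moreover regular and nowhere proportional to~$f_0$: away from~$\Delta_y$ because $b(f,f_0)$ does not vanish, and on~$\Delta_y$ because~$\bar f$ does not vanish and~$b$ is non-degenerate. Requiring in addition that~$f$ be $A$-general cuts out an open subset of~$\sB$ isomorphic to $Z(f_0)$.

(iii) Let $d=d(E,A)$ be as in Lemma~\ref{lem:span}. Choose a line bundle $A'\supset A$ whose degree is large enough for Lemma~\ref{lem:hecke} with $m=d$. We may assume that $\deg(LL_0M)\geq d(E_0,A')$. Let~$y$ be a geometric point of~$Y$. As the fibres of~$E_0$ along~$\Delta_y$ are spanned by isotropic vectors, Lemma~\ref{lem:span} provides an $A'$-general pair $(y,e)$. This pair lies in~$Q^0$, and $H^1(E_0^eL(-D))=0$ for every divisor~$D$ of degree~$\leq d$.

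Taking for~$D$ a point of~$\Delta_y$ shows that a general point~$\bar f$ of the affine space $\sB_{(y,e)}$ vanishes nowhere on~$\Delta_y$. Now take for~$D$ a set of~$d$ points outside of $\Delta_y\cup\Sigma$. For $c\in D$, the values $f(c)$ can then be prescribed independently among the isotropic vectors~$x$ such that $b(x,f_0(c))=y(c)$. These vectors span the fibre. By Lemma~\ref{lem:span}, some point of $\sB_{(y,e)}$, and hence a general one, yields an $A$-general~$f$. This proves surjectivity.

If~$y$ is as in the last assertion, then~$q_0$ is isotropic along~$\Delta_y$, so that~$Q_y$ is $K'$-rational. By~(ii), so is the non-empty variety $Z(f_0)_y$. It has a $K'$-point since~$K'$ is infinite.
\end{proof}

\subsection{Rational parametrisations}

The generic fibre of $Q\to Y$ need not have a rational point. We get around this by means of a base change from a rational variety.

\begin{prop}
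\label{prop:cover}
Suppose that~$f_0$ is admissible, and that~$K'$ is contained in a complete non-archimedean field~$\Omega$ in which~$K$ is dense. If $\deg A$, and then $\deg L$, are large enough, every $f\in Z(f_0)(\Omega)$ is the image of an $\Omega$-point by a smooth $K'$-morphism $P\to Z(f_0)$ from a $K'$-rational variety~$P$.
\end{prop}

\begin{proof}
Fix a line bundle~$B$ on~$C$ such that $H^1(E_0L_0B)=0$. We take $\deg A$ large enough for Lemma~\ref{lem:hecke} with $m=\deg B+1$. Set $L'=LB^{-1}$ and $L''=LB^{-2}L_0^{-1}$. As~$f_0$ is admissible, the line bundle~$L''$ is defined over~$K$. We may assume that it is very ample. Note that
\begin{equation}
\label{eq:bundles}
L'^2M=(LL_0M)L''\qquad\text{and}\qquad L'L''^{-1}=L_0B.
\end{equation}
Let $\theta:H^0(E_0L')\to H^0(L'^2M)$ be the morphism of affine spaces over~$K'$ induced by~$q_0$. Let $(y,e)\in Q^0(\Omega)$ be the image of~$f$. The construction of~$P$ takes three steps.

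\begin{Step}
\label{step:u}
There is a nowhere vanishing section $w\in H^0(C_\Omega,E_0L')$ at which~$\theta$ is smooth and such that~$y$ divides $q_0(w)$.
\end{Step}

By Lemma~\ref{lem:hecke}, the bundle $E_0^eL'$ is globally generated. Let~$w$ be a general section of it, viewed as a section of $E_0L'$. It does not vanish away from~$\Delta_y$ since the rank is~$\geq 2$. It spans~$e$ along~$\Delta_y$, so that~$y$ divides $q_0(w)$. Finally, $q_0(w)$ does not vanish on~$\Sigma$, since~$q_0$ is non-zero on every fibre. It follows that $b(w,-):E_0\to L'M$ is surjective.

As $(y,e)$ is $A$-general, no non-zero morphism $E_0\to A$ kills~$w$. Since~$E_0$ has rank~$\geq 3$, we can apply Lemma~\ref{lem:vanishing} as in the proof of Proposition~\ref{prop:structure}~(i). We find that $H^1(\Ker(b(w,-))L')=0$. Hence the differential of~$\theta$ at~$w$ is onto.

\begin{Step}
\label{step:z}
We may assume that $q_0(w)=yz$, where $z\in H^0(C,L'')$ is defined over~$K$ and has a reduced divisor~$\Gamma$ disjoint from~$\Sigma$.
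\end{Step}

Write $q_0(w)=yz_0$ with $z_0\in H^0(C_\Omega,L'')$. As~$K$ is dense in~$\Omega$, there are sections~$z$ with the required properties arbitrarily close to~$z_0$. As~$\theta$ is smooth at~$w$, we can then solve $q_0(w')=yz$ with~$w'$ close to~$w$. The section~$w'$ still has the properties stated in Step~\ref{step:u}, and we substitute it for~$w$.

We now fix~$z$. Let~$T$ be the $K'$-variety of pairs $(w_1,y_1)\in H^0(E_0L')\times Y$ such that $q_0(w_1)=y_1z$, such that~$w_1$ vanishes nowhere, and such that~$\theta$ is smooth at~$w_1$. It contains the $\Omega$-point $(w,y)$. The projection $T\to Y$ is smooth, by base change.

\begin{Step}
The varieties~$T$ and $P=T\times_YZ(f_0)$ are $K'$-rational.
\end{Step}

Since~$y_1$ is determined by~$w_1$, the variety~$T$ is an open subset of the variety of sections of $E_0L'$ whose restriction to~$\Gamma_{K'}$ is isotropic and nowhere zero. By~\eqref{eq:bundles} and by the choice of~$B$, the restriction map $H^0(E_0L')\to H^0(\Gamma_{K'},E_0L')$ is onto. Hence~$T$ is a non-empty open subset of the product of an affine space with the Weil restriction, from~$\Gamma_{K'}$, of the punctured affine cone $\{q_0=0\}$. Now~$\Gamma$ consists of closed points of $C\setminus\Sigma$, so that~$q_0$ is non-degenerate and isotropic along~$\Gamma_{K'}$. This cone is therefore rational, and so is~$T$.

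The morphism $T\times_YQ\to T$ has a section, given by the line spanned by~$w_1$ along~$\Delta_{y_1}$. Its generic fibre is thus rational, and $T\times_YQ$ is $K'$-rational. The variety~$P$ contains the $\Omega$-point $((w,y),f)$. By Proposition~\ref{prop:structure}~(ii), it is open in a torsor under a vector bundle on an open subset of $T\times_YQ$. Hence it is $K'$-rational.

As the projection $P\to Z(f_0)$ is smooth, the proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
(i) By Lemma~\ref{lem:model} and Hensel's lemma, over the completed local ring of~$C_{K'}$ at each point above~$\Sigma$, the form~$q$ has a zero whose reduction is outside of the radical. A smooth quadric with a rational point satisfies weak approximation. Hence there is an isotropic line over $K'(C)$ close to these local zeros. Its saturation in~$E$ is a regular zero~$f_0$. As $K'/K$ is algebraic, Proposition~\ref{prop:structure}~(iii) applies to any $y\in Y(K')$. It yields a $K'$-point of~$Z$, which is an admissible zero.

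(ii) Let~$f_i$ be an admissible zero over~$K_i$. Choose~$A$, and then~$L$, of large enough degree for both~$f_1$ and~$f_2$. As~$f_1$ is admissible, we can apply Proposition~\ref{prop:structure}~(iii) to a section~$y$ defined over~$K$. Thus $Z(\Omega)\neq\varnothing$. By Proposition~\ref{prop:structure}~(i), the open subset $Z(f_1)_\Omega\cap Z(f_2)_\Omega$ of the smooth variety~$Z_\Omega$ is dense, hence has an $\Omega$-point. Apply Proposition~\ref{prop:cover} to this point, once with~$f_1$ and once with~$f_2$.
\end{proof}

\section{Surfaces over complete fields}
\label{sec:complete}

\subsection{The local-global principle}

In~\S\ref{sec:complete}, we let~$k$ be a complete non-archimedean field of characteristic~$0$ such that $\sqrt{|k^*|}\neq\R_{>0}$.

\begin{thm}
\label{thm:lgp}
Let~$S$ be a smooth, projective, geometrically connected surface over~$k$, and~$q$ be a quadratic form of dimension~$\geq 5$ over $F=k(S)$. Assume that
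\begin{enumerate}[(a)]
\item $q$ is isotropic over~$F_v$ for every $v\in V(F/k)$;
\item $q$ has Witt index~$\geq 2$ over the completion of~$F$ along all but finitely many irreducible curves of~$S$.
\end{enumerate}
Then~$q$ is isotropic over~$F$.
\end{thm}

The proof is given in~\S\ref{subsec:prooflgp}. It uses the corresponding result for curves.

\begin{thm}[{Mehmeti \cite[Corollary~3.19]{Meh}}]
\label{thm:mehmeti}
Let~$F'$ be the function field of a curve over a complete non-archimedean field~$k'$ of characteristic~$\neq 2$. A quadratic form of dimension~$\geq 3$ over~$F'$ is isotropic if it is isotropic over~$F'_v$ for all $v\in V(F'/k')$.
\end{thm}

\subsection{Patching along rational parametrisations}
\label{subsec:patching}

Let $\Pan$ be the Berkovich projective line and~$\sM$ be its sheaf of meromorphic functions. Set $K=k(t)=\sM(\Pan)$. Let $U_1$ and~$U_2$ be connected affinoid domains of $\Pan$ whose intersection is a single point~$\eta$ of type~$3$. The fields $K_i=\sM(U_i)$ embed into the completed residue field~$\Omega$ of~$\eta$, in which~$K$ is dense, and $K_1\cap K_2=\sM(U_1\cup U_2)$.

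The sum map $\sO(U_1)\oplus\sO(U_2)\to\Omega$ is surjective, by Tate's acyclicity theorem or by the vanishing of $H^1(\Pan,\sO)$ (see \cite[\S1]{Meh}). Endow the Banach algebras $\sO(U_i)$ with their supremum norms. By the open mapping theorem, there is a constant $\gamma\geq 1$ such that every $x\in\Omega$ can be written as
\begin{equation}
\label{eq:split}
x=x_1+x_2,\qquad x_i\in\sO(U_i),\qquad\|x_i\|\leq\gamma|x|.
\end{equation}

The next lemma adapts to our situation the successive approximations by which rational groups are factorised in \cite[Theorems~2.5 and~3.2]{HHK} and in \cite[\S1]{Meh}.

\begin{lem}
\label{lem:patching}
Let~$Z$ be a smooth $K$-variety. For $i\in\{1,2\}$, let $\pi_i:P_i\to Z_{K_i}$ be a smooth morphism from a $K_i$-rational variety. If there are points $p_i\in P_i(\Omega)$ such that $\pi_1(p_1)=\pi_2(p_2)$, then $Z(K_1\cap K_2)\neq\varnothing$.
\end{lem}

\begin{proof}
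The variety $P_{1,\Omega}\times_{Z_\Omega}P_{2,\Omega}$ is smooth, and so are its two projections. After moving its $\Omega$-point $p=(p_1,p_2)$, we can therefore replace each~$P_i$ with any dense open subset. We may thus assume that~$P_i$ is open in an affine space of dimension~$n_i$.

Choose an analytic chart~$\chi$ of $Z(\Omega)$ around $\pi_1(p_1)$, with values in~$\Omega^d$. The map
\[
\Phi(a_1,a_2)=\chi(\pi_1(a_1))-\chi(\pi_2(a_2))
\]
is analytic near $p\in\Omega^{n_1}\times\Omega^{n_2}$ and vanishes at~$p$. Its partial differentials $J_1$ and~$J_2$ at~$p$ are both surjective. We use maximum norms on vectors and matrices. As~$K$ is dense in~$\Omega$, there are $n_i\times d$ matrices~$S_i$ with entries in~$K$ such that $|J_iS_i-\mathrm{Id}|\leq 1/(2\gamma)$. Let $s=\max(1,|S_1|,|S_2|)$. Choose $r>0$ so small that~$\Phi$ is defined on the closed ball of radius~$r$ around~$p$, and that
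\[
|\Phi(a+h)-\Phi(a)-J_1h_1-J_2h_2|\leq|h|/(2\gamma s)
\]
whenever~$a$ and $a+h$ lie in this ball.

Suppose that~$a$ lies in the ball and that $|\Phi(a)|\leq r/(\gamma s)$. Applying~\eqref{eq:split} to each coordinate, write $-\Phi(a)=x_1+x_2$, and set $h=(S_1x_1,S_2x_2)$. Then $|h|\leq\gamma s|\Phi(a)|\leq r$. By the ultrametric inequality, the point $a+h$ lies in the ball and $|\Phi(a+h)|\leq|\Phi(a)|/2$.

Iterate this construction, starting from a point with coordinates in~$K$ that is close enough to~$p$. The successive vectors~$x_i$ decrease geometrically in norm, so that their sum converges in $\sO(U_i)^d$. In the limit, we obtain points $a_i\in P_i(K_i)$ such that $\pi_1(a_1)=\pi_2(a_2)$ in $Z(\Omega)$. The coordinates of this point in an affine open subset of~$Z$ lie in $K_1\cap K_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lgp}}
\label{subsec:prooflgp}

A general pencil of hyperplane sections of~$S$ identifies~$F$ with $K(C)$, where~$C$ is a smooth, projective, geometrically connected curve over $K=k(t)$. The closed points of~$C$ define elements of $V(F/k)$, all but finitely many of which come from curves of~$S$. Hypothesis~(H) therefore holds, and we adopt the terminology of~\S\ref{subsec:admissible}.

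\begin{lem}
\label{lem:local}
Every $x\in\Pan$ has a connected open neighbourhood~$V_x$ such that~$q$ has an admissible zero over $\sM(V_x)$.
\end{lem}

\begin{proof}
If~$x$ is a rigid point, let~$w$ be an absolute value of~$K$ associated with the order of vanishing at~$x$. Otherwise, let~$w$ be the absolute value defined by~$x$. In the first case, the local ring~$\sO_x$ is a henselian discrete valuation ring, and in the second it is a henselian valued field (see \cite[Theorems~2.1.5 and~2.3.3]{Berk}). In both cases, its fraction field~$\sM_x$ contains a henselisation~$K^h$ of $(K,w)$.

We claim that~$q$ is isotropic over $K_w(C)$. By Theorem~\ref{thm:mehmeti}, it suffices to check this over the completion at each $v\in V(K_w(C)/K_w)$. If~$v$ is non-trivial on~$F$, its restriction belongs to $V(F/k)$, and~(a) applies. Otherwise, it is associated with a closed point of~$C_{K_w}$ lying above the generic point of~$C$. The residue field of this point is a finite extension of~$K_w$ that contains~$F$. It thus contains the completion of~$F$ at an element of $V(F/k)$. We conclude by~(a) and Hensel's lemma.

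The claim means that for some line bundle~$L$ on~$C$, the $K$-scheme of non-zero sections of~$EL$ annihilated by~$q$ has a $K_w$-point. Now any $K^h$-scheme of finite type with a $K_w$-point has a $K^h$-point. Indeed, as the characteristic is~$0$, after passing to an open subset of the Zariski closure of the given point, we may assume that the scheme is \'etale over an affine space. One then uses the implicit function theorem and the fact that~$K^h$ is dense and algebraically closed in~$K_w$.

Hence~$q$ is isotropic over $K^h(C)$. By Theorem~\ref{thm:param}~(i), it has an admissible zero over $K^h\subset\sM_x$. This zero has finitely many coordinates, which are meromorphic on a connected open neighbourhood of~$x$.
\end{proof}

As $\sqrt{|k^*|}\neq\R_{>0}$, every open cover of $\Pan$ is refined by a finite cover by connected affinoid domains, any two of which meet in a finite set of points of type~$3$ (a \emph{nice} cover, see \cite[\S2]{Meh}). Let $U_1,\dots,U_n$ be such a refinement of the cover~$(V_x)$. Then~$q$ has an admissible zero over each $\sM(U_j)$.

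Number the~$U_j$ so that every $W_j=U_1\cup\dots\cup U_j$ is connected. If $W_j\neq\Pan$, then~$W_j$ is an affinoid domain. The non-empty finite set $W_j\cap U_{j+1}$ is connected, since $\Pan$ is uniquely path-connected, and thus consists of one point of type~$3$. By Theorem~\ref{thm:param}~(ii) and Lemma~\ref{lem:patching}, if~$q$ has an admissible zero over $\sM(W_j)$, it has one over $\sM(W_{j+1})$. By induction, it has one over $\sM(\Pan)=K$. Hence~$q$ is isotropic over $K(C)=F$.\qed

\subsection{Applications}

\begin{cor}
\label{cor:padic}
Let~$F$ be the function field of a surface over a $p$-adic field~$k$. A quadratic form of dimension~$\geq 11$ over~$F$ is isotropic if it is isotropic over~$F_v$ for all $v\in V(F/k)$.
\end{cor}

\begin{proof}
After replacing~$k$ with its algebraic closure in~$F$, we can write $F=k(S)$ with~$S$ as in Theorem~\ref{thm:lgp}. The form has non-degenerate reduction along almost all curves $D\subset S$. One has $u(k(D))=8$, by Parimala and Suresh~\cite{PS} for odd~$p$ and by Leep~\cite{Leep} in general. The reduction therefore has Witt index~$\geq 2$, and condition~(b) follows from Hensel's lemma.
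\end{proof}

To verify condition~(a), we shall use the following standard estimate.

\begin{lem}
\label{lem:springer}
Let~$F$ have transcendence degree~$d$ over~$k$, and let $v\in V(F/k)$. Let $\Gamma_0\subset\Gamma$ and $\ell_0\subset\ell$ be the value groups and the residue fields of~$v|_k$ and of~$v$. Assume that $\mathrm{char}(\ell)\neq 2$, and let~$j$ be the transcendence degree of $\ell/\ell_0$. Then $j\leq d$, and $j<d$ if~$v$ is trivial on~$k$. Moreover
\[
u(F_v)\leq
\begin{cases}
2^{d-j}\,u(\ell)&\text{if $\Gamma_0$ is divisible (for instance trivial),}\\
2^{d-j+1}\,u(\ell)&\text{if $\Gamma_0\simeq\Z$.}
\end{cases}
\]
\end{lem}

\begin{proof}
By Abhyankar's inequality, the rational rank~$r$ of $\Gamma/\Gamma_0$ satisfies $r+j\leq d$. This proves the first assertion. A torsion-free abelian group~$\Lambda$ of rational rank~$n$ satisfies $|\Lambda/2\Lambda|\leq 2^n$. Applying this to $\Gamma/\Gamma_0$ in the first case and to~$\Gamma$ in the second bounds $|\Gamma/2\Gamma|$ by~$2^r$ and by~$2^{r+1}$ respectively.

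By Springer's theorem for henselian valued fields, the residue forms identify the Witt group of~$F_v$ with a direct sum of $|\Gamma/2\Gamma|$ copies of that of~$\ell$, and the residue forms of an anisotropic form are anisotropic. Hence $u(F_v)\leq|\Gamma/2\Gamma|\,u(\ell)$.
\end{proof}

A torsion form is already defined, and torsion, over a finitely generated subfield. Upper bounds on~$u$ therefore pass from finitely generated extensions to arbitrary extensions of the same transcendence degree. We use this without further mention.

\begin{cor}
\label{cor:doubling}
Suppose that~$k$ is discretely valued, with residue field~$\kappa$ of characteristic~$\neq 2$. Let $n\geq 1$ be such that $u(\ell)\leq 2^jn$ for every finitely generated extension $\ell/\kappa$ of transcendence degree $j\leq 2$. Then $u(F)\leq 2^{d+1}n$ for every extension $F/k$ of transcendence degree $d\leq 2$.
\end{cor}

\begin{proof}
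We may assume that~$F$ is finitely generated and, after replacing~$k$ with a finite extension, that~$k$ is algebraically closed in~$F$. We argue by induction on~$d$. By Lemma~\ref{lem:springer}, one has $u(F_v)\leq 2^{d+1}n$ for all $v\in V(F/k)$: use the hypothesis if~$v$ is non-trivial on~$k$, and the induction hypothesis otherwise. This settles the case $d=0$ and, by Theorem~\ref{thm:mehmeti}, the case $d=1$.

If $d=2$, a torsion form of dimension~$>8n$ thus satisfies~(a). Along almost all curves~$D$, its reduction is a torsion form of the same dimension over $k(D)$. As $u(k(D))\leq 4n$, condition~(b) holds as well.
\end{proof}

\section{Real closed fields}
\label{sec:real}

\subsection{Pfister's conjecture in transcendence degree two}

\begin{thm}
\label{thm:u}
Let~$F$ be a field of transcendence degree~$2$ over a real closed field~$R$. Then $u(F)\leq 4$, with equality if~$F$ is finitely generated over~$R$.
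\end{thm}

We rely on two known cases of Pfister's conjecture. The first is Benoist's theorem \cite[Theorem~0.12]{Ben}, which is Theorem~\ref{thm:u} for $R=\R$. The second is the bound
\begin{equation}
\label{eq:witt}
u(\ell)\leq 2^j\quad\text{if $\ell$ has transcendence degree $j\leq 1$ over a real closed field.}
\end{equation}
For $j=1$, it follows from the isotropy of totally indefinite forms of dimension~$\geq 3$ (see \cite[Satz~22]{Witt} over~$\R$ and \cite[\S5]{ELP} in general). Reductions to valuations of rank one, such as the one below, are used for function fields of curves in~\cite{BDM}.

\begin{proof}[Proof of Theorem~\ref{thm:u}]
Let us say that~$R$ is \emph{good} if $u(F)\leq 4$ for all~$F$ of transcendence degree~$2$ over~$R$. It suffices to test this on finitely generated fields. Those that contain $\sqrt{-1}$ are covered by the Tsen--Lang theorem. We may therefore restrict to the fields $F=R(S)$, where~$S$ is a smooth, projective, geometrically connected surface.

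A real closed subfield~$R$ of a good field~$R'$ is good. Indeed, a torsion form~$q$ of dimension $N\geq 5$ over $R(S)$ becomes isotropic over $R'(S)$. After clearing denominators, it has a non-trivial zero in $W\otimes_RR'$ for some finite-dimensional $R$-subspace $W\subset R(S)^N$. By the Tarski--Seidenberg principle, it has one in~$W$. In particular, all archimedean real closed fields are good, by Benoist's theorem.

A surface over~$R$ and a torsion form over its function field descend to a real closed subfield of finite transcendence degree over~$\Q$. It thus suffices to prove that such fields are good. We argue by induction on the transcendence degree of~$R$ over~$\Q$, and we may assume that~$R$ is non-archimedean.

The convex valuation rings of~$R$ form a finite chain. The largest one distinct from~$R$ has rank one. Its value group is countable and divisible, and its residue field~$R_0$ is real closed. By Abhyankar's inequality, the field~$R_0$ has smaller transcendence degree than~$R$, hence is good. Let~$k$ be the completion of~$R$. Being henselian with divisible value group and real closed residue field, it is real closed. It is now enough to show that~$k$ is good.

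Let~$q$ be a torsion form of dimension~$\geq 5$ over $F=k(S)$. We check the hypotheses of Theorem~\ref{thm:lgp}. Let $v\in V(F/k)$, and let~$\ell$ and~$j$ be as in Lemma~\ref{lem:springer}. If~$v$ is non-trivial on~$k$, then~$\ell$ has transcendence degree $j\leq 2$ over~$R_0$. Otherwise, it has transcendence degree $j\leq 1$ over~$k$. In both cases $u(\ell)\leq 2^j$, by~\eqref{eq:witt} and because~$R_0$ is good. As the value group of~$v|_k$ is divisible, Lemma~\ref{lem:springer} gives $u(F_v)\leq 4$. This proves~(a).

Along almost all curves $D\subset S$, the reduction of~$q$ is a torsion form of dimension~$\geq 5$ over $k(D)$. Its anisotropic part has dimension~$\leq 2$ by~\eqref{eq:witt}, so that its Witt index is~$\geq 2$. This proves~(b). Hence~$q$ is isotropic, and~$k$ is good.

It remains to see that $u(F)\geq 4$ when~$F$ is finitely generated. On a smooth model of~$F$, choose a closed point with residue field $R(\sqrt{-1})$, and two functions $a_1$, $a_2$ that take the value $\sqrt{-1}$ and have independent differentials at this point. The functions $x_i=1+a_i^2$ are local parameters, so that~$F$ embeds into $R(\sqrt{-1})((x_1))((x_2))$. The form $\langle 1,-x_1\rangle\otimes\langle 1,-x_2\rangle$ is therefore anisotropic. It is torsion because~$x_1$ is a sum of squares.
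\end{proof}

\subsection{Two consequences}

The first corollary extends \cite[Theorem~0.4]{Ben} to all real closed fields. Its link with the $u$-invariant goes back to \cite[Proposition~9]{Pfi82}.

\begin{cor}
\label{cor:perind}
Let~$F$ be the function field of a surface over a real closed field. If $\alpha\in\Br(F)$ vanishes over every real closure of~$F$, its index is equal to its period.
\end{cor}

\begin{proof}
Let~$n$ be the period of~$\alpha$. By de Jong's theorem~\cite{dJ}, period and index coincide over $F(\sqrt{-1})$, so that the index of~$\alpha$ divides~$2n$. As period and index have the same prime factors, this concludes if~$n$ is odd.

If $n=2$, Albert's theorem shows that~$\alpha$ is the class of a biquaternion algebra. Its Albert form has dimension~$6$ and is hyperbolic over every real closure of~$F$. It is thus isotropic by Theorem~\ref{thm:u}, which means that~$\alpha$ has index~$2$.

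If $n=2m$, the previous case shows that~$m\alpha$ is split by a quadratic extension~$F'$ of~$F$. The period of~$\alpha_{F'}$ divides~$m$, and we conclude by induction on~$n$.
\end{proof}

A statement valid over all real closed fields entails degree bounds over~$\R$, by a compactness argument (see \cite[\S9.1]{BW} for the case of algebraic cycles). We spell this out for the plane.

\begin{cor}
\label{cor:bounded}
For every integer~$e$, there is an integer~$\delta$ with the following property. Let $a_1,\dots,a_6\in\R[x,y]$ be non-zero polynomials of degree~$\leq e$, exactly three of which are positive at each point of~$\R^2$ where none of them vanishes. Then the equation $\sum a_if_i^2=0$ has a non-trivial solution in polynomials $f_i\in\R[x,y]$ of degree~$\leq\delta$.
\end{cor}

\begin{proof}
Otherwise, choose a counterexample for each~$\delta$. Their ultraproduct is a $6$-tuple of polynomials over a non-principal ultrapower~$R$ of~$\R$. It satisfies the same sign condition, and the equation has no non-trivial solution in $R[x,y]$. By the Artin--Lang theorem, the form $\langle a_1,\dots,a_6\rangle$ has signature zero at every ordering of $R(x,y)$. This contradicts Theorem~\ref{thm:u}.
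\end{proof}

\subsection{Counterexamples to the Hasse principle}

We finally show that Theorem~\ref{thm:lgp} fails for forms of dimension~$4$, and that it fails in every dimension~$\geq 5$ if condition~(b) is dropped. The obstruction is a cohomology class of the real locus that is not algebraic, in the spirit of \cite[Theorem~0.5]{Ben}.

Let $k=\R((\varepsilon))$. Consider the elliptic curves
\[
X_1:\ w_1^2=s_1(s_1-1)(s_1-1-\varepsilon),\qquad X_2:\ w_2^2=s_2^3-s_2
\]
over~$k$, and set $S=X_1\times X_2$ and $F=k(S)$.

\begin{prop}
\label{prop:cex}
For every $n\geq 0$, the form $q_n=\langle s_1,s_2,-s_1s_2\rangle\perp n\times\langle 1\rangle$ is anisotropic over~$F$ but isotropic over~$F_v$ for all $v\in V(F/k)$. The form $\langle 1,-s_1,-s_2,s_1s_2\rangle$ is anisotropic over~$F$ but hyperbolic over all~$F_v$.
\end{prop}

\begin{proof}
Let $\alpha=(s_1,s_2)\in\Br(F)$. Over any extension of~$F$, the isotropy of~$q_0$, the isotropy of $\langle 1,-s_1,-s_2,s_1s_2\rangle$ and the hyperbolicity of the latter form are all equivalent to the vanishing of~$\alpha$. It thus suffices to prove that~$\alpha$ vanishes over every~$F_v$ and that every~$q_n$ is anisotropic.

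The divisor of~$s_i$ on~$X_i$ is divisible by~$2$. Hence~$s_i$ defines an \'etale double cover of~$X_i$, and $\alpha\in\Br(S)$. The functions~$s_1$ and $\rho=1-\varepsilon/(s_1-1)$ agree up to a square. At any point of~$X_1$ with values in a complete valued extension of~$k$, either $|s_1-1|<1$ or $|\rho-1|<1$, so that the cover of~$X_1$ splits there. Thus~$\alpha$ vanishes at all points of~$S$ with values in such an extension. This covers the~$F_v$ for which~$v$ is non-trivial on~$k$, as well as the closed points of~$S$. By Hensel's lemma and Theorem~\ref{thm:mehmeti}, it follows that~$\alpha$ also vanishes at the generic point of every curve of~$S$. If~$v$ is trivial on~$k$, the class~$\alpha$ therefore vanishes at the centre of~$v$ on~$S$, hence over~$F_v$ by Hensel's lemma.

Let~$R$ be the real closure of~$k$ in which $\varepsilon>0$, and suppose that~$q_n$ is isotropic over $R(S)$. As $s_1\geq 0$ on $X_1(R)$, there are $x,y\in R(S)$, not both zero, such that
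\begin{equation}
\label{eq:ineq}
s_2(x^2-s_1y^2)\leq 0
\end{equation}
at all points of $S(R)$ where these functions are defined. Since~$s_2$ takes both signs, neither~$x$ nor~$y$ is zero. On~$X_1$, write $\divi(s_1)=2(P-O)$, where $P=(0,0)$ and~$O$ is the point at infinity. Consider the divisor
\[
D=\min\big(\divi(x),\ \divi(y)+(P-O)\times X_2\big)
\]
on~$S_R$. Two effective divisors with no common component meet in finitely many points. Hence, for all but finitely many $p\in X_2(R)$, the restrictions to $X_1\times\{p\}$ satisfy $D_p=\min(\divi(x_p),\divi(y_p)+P-O)$.

The oval $\{0\leq s_1\leq 1\}$ of $X_1(R)$ contains~$P$ but not~$O$. The parity of the number of points of a divisor on this oval, counted with multiplicities, depends only on its linear equivalence class, since a rational function changes sign an even number of times along the oval. If $s_2(p)<0$, then~\eqref{eq:ineq} shows that~$D_p$ agrees with $\divi(x_p)$ on the oval, so that this number is even. If $s_2(p)>0$, it shows that~$D_p$ agrees with $\divi(y_p)+P$ on the oval, so that this number is odd.

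The morphism $X_{2,R}\to\mathrm{Pic}_{X_{1,R}/R}$ defined by~$D$ is therefore not constant, and~$X_1$ and~$X_2$ are geometrically isogenous. This is absurd, as~$X_1$ has multiplicative reduction while~$X_2$ has good reduction.
\end{proof}

\end{document}
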